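\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\k{{\bf k}}
\def\K{{\cal K}}
\def\D{{\cal D}}
\def\G{{\cal G}}
\def\Lm{{\Lambda}}
\def\Om{{\Omega}}
\def\ep{{\epsilon}}
\def\dist{{\rm dist}}
\def\Hom{{\rm Hom}}
\def\ev{{\rm ev}}
\def\hb{\vrule height0.18cm width0.14cm $\,$}
\numberwithin{equation}{section}
\title{Four closed geodesics on bumpy Finsler $n$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We show that a bumpy Finsler metric on a simply connected rational homology
$n$-sphere, $n\ge3$, has at least four prime closed geodesics. Nothing is assumed about
curvature or Morse indices. This proves Anosov's conjecture for all bumpy metrics on
$S^3$ and $S^4$. For metrics which need not be bumpy, we obtain $n$ prime closed geodesics
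if all mean indices exceed $n-1$. This proves the conjecture for pinched Finsler spheres of
even dimension.}
\end{abstract}

\section{Introduction and the main results}

We begin with the basic notions.

{\bf Definition 1.1.} (cf. \cite{BCS}) {\it A Finsler metric on a manifold $M$ is a function
$F:TM\to[0,\infty)$ which is positively homogeneous of degree one and, away from the zero
section, is smooth with $F^2$ having positive definite fibrewise Hessian. For compact $M$,
its reversibility is $\lambda=\max\{F(-v)\,|\,F(v)=1\}$.}

A closed geodesic $c:S^1=\R/\Z\to M$ has the iterates $c^m(t)=c(mt)$. It is {\it prime} if
it is not a proper iterate. Two prime closed geodesics are identified when they differ by a
translation of the parameter. The metric is {\it bumpy} if no closed geodesic, prime or not,
has $1$ as an eigenvalue of its linearized Poincar\'e map. We write $i(c)$ for the Morse
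index and $\hat i(c)=\lim i(c^m)/m$ for the mean index.

A. Katok \cite{Kat} found bumpy Finsler metrics on $S^n$ with exactly
$$ \kappa=2\left[\frac{n+1}{2}\right] $$
prime closed geodesics (cf. \cite{Zil}). The conjecture of D. V. Anosov \cite{Ano} says that
no Finsler metric on $S^n$ has fewer. V. Bangert and Y. Long \cite{BaL} proved it for $n=2$.

For bumpy metrics and $n\ge3$, H. Duan and Y. Long \cite{DuL} and H.-B. Rademacher
\cite{Rad4} obtained two prime closed geodesics. The larger bounds known to us all need a
further hypothesis. W. Wang \cite{Wan} obtained $\kappa$ under the pinching condition
\begin{equation}\label{pinch}
\mbox{all flag curvatures lie in }\left(\Big(\frac{\lambda}{1+\lambda}\Big)^2,\,1\right].
\end{equation}
By \cite{DLW} and \cite{GGM}, one also has $\kappa$ if no closed geodesic has index $0$ for
even $n$, or index $0$ or $1$ for odd $n$. Other index exclusions are treated in \cite{AbM}.
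If $n$ is odd and only the index $0$ is excluded, the bound is $(n+5)/2$, by work of H. Duan and
D. Xie extended by P. Liu \cite{Liu}.

Without bumpiness much less is known. Under (\ref{pinch}), G. Dong and H. Duan \cite{DoD}
recently obtained $n/2+1$ prime closed geodesics for even $n\ge4$. Riemannian spheres have
infinitely many by \cite{OAI} and \cite{CDZ}, but those proofs use the reversal of loops.

Throughout this paper $M$ is a closed simply connected manifold of dimension $n\ge3$ with
the rational homology of $S^n$. Our main result is the following.

{\bf Theorem 1.2.} {\it Every bumpy Finsler metric on $M$ has at least four prime closed
geodesics. In particular, Anosov's conjecture holds for all bumpy Finsler metrics on $S^3$
and on $S^4$.}

Since $\kappa\ge4$, it is a consequence of the next statement.

{\bf Theorem 1.3.} {\it Suppose that a bumpy Finsler metric on $M$ has fewer than $\kappa$
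prime closed geodesics. Then at least two of them have even index, and at least two have odd
index. Moreover, one of them satisfies $i(c)\equiv n \pmod 2$ and $0<\hat i(c)<1$.}

The same method applies to degenerate metrics.

{\bf Theorem 1.4.} {\it Let $F$ be any Finsler metric on $M$ such that $\hat i(c)>n-1$ for
every closed geodesic $c$. Then $F$ has at least $n$ prime closed geodesics.}

{\bf Corollary 1.5.} {\it Every Finsler metric on $S^n$, $n\ge3$, satisfying (\ref{pinch}) has
at least $n$ prime closed geodesics. For even $n$ this is the number conjectured by Anosov.}

We do not obtain the whole conjecture. For bumpy metrics it remains open when $n\ge5$ and the
situation of Theorem 1.3 occurs. For degenerate metrics we need the hypothesis of Theorem 1.4,
and for odd $n$ our bound is $\kappa-1$.

The proofs compare the sublevel sets of the energy with truncations of the chain complex of
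the whole loop space. If there are finitely many prime closed geodesics, the difference has
homology of bounded dimension (Section 4 and Lemma 5.1) and satisfies a Smith inequality
(Section 3 and Lemma 5.2). So its dimension is constant on long intervals. This forces the
Morse-type numbers to be eventually periodic (Theorem 5.5).

Several ideas come from earlier work. The combination of a Smith inequality with a bound on
the lengths of bars is that of E. \c Cineli, V. Ginzburg and B. G\"urel \cite{CGG}, who treat
dynamically convex Reeb flows on spheres; see also \cite{She}. A rank inequality for doubled
loops is used in \cite{OAI} and \cite{CDZ}. Theorem 4.1 contains the resonance theorem of
N. Hingston and H.-B. Rademacher \cite{HiR} for our coefficient fields. For Riemannian metrics
and $\F_2$-coefficients, it is the uniform filling estimate of \cite{CDZ}, whose strategy comes
from \cite{OAI}. Our proof is different. It uses the sheaf kernel of a geodesic flow
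\cite{GKS} and spherical twists \cite{SeT}. The spaces $Z_k$ of Section 3 come from the stable
splitting of the free loop space of a suspension (cf. \cite{CaC}). Finally, the last assertion
of Theorem 1.3 is the analogue of a theorem of Z. Fan and Z. Zhao \cite{FaZ} on star-shaped
hypersurfaces.

We write $[a]$ and $\{a\}$ for the integer and fractional parts of $a\in\R$, and $\|a\|$ for
its distance to $\Z$. Unless $\Q$ is mentioned, coefficients lie in the field $\F_p$, where
$p$ is an odd prime, and $G\subset S^1$ is the subgroup of order $p$.

\section{Critical modules of iterated closed geodesics}

Let $\Lm$ be the space of $H^1$-loops in $M$, with its $S^1$-action and the energy
$E(\gamma)=\frac12\int_0^1F(\dot\gamma)^2$. Put
$$ \Lm^t=\{\gamma\in\Lm\,|\,\sqrt{2E(\gamma)}<t\}. $$
By a {\it critical value} we mean the length of a closed geodesic. Let $\ev:\Lm\to M$ be the
evaluation at $0$, and put $\Om=\Om_q=\ev^{-1}(q)$ and $\Om^t=\Om\cap\Lm^t$. The iteration
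map $\phi_p(\gamma)=\gamma^p$ identifies $\Lm^{t/p}$ with the fixed set of $G$ in $\Lm^t$.

We use two facts from index theory (cf. \cite{LLo}, \cite{Lon}, and Section 4 of \cite{DuL}).
Let $c$ be a prime closed geodesic, $\Delta=\hat i(c)$, and let $\nu$ denote the nullity. Then
\begin{equation}\label{ineq}
m\Delta-(n-1)\le i(c^m)\le i(c^m)+\nu(c^m)\le m\Delta+(n-1).
\end{equation}
If $F$ is bumpy, there are irrational numbers $\theta_1,\dots,\theta_h$, with $0\le h\le n-1$,
such that
\begin{equation}\label{iter}
i(c^m)=m\Delta+\sum_{l=1}^h\big(1-2\{m\theta_l\}\big)\qquad\forall\,m\in\N.
\end{equation}
In that case $c^m$ is called {\it good} if $i(c^m)-i(c)$ is even. Either all iterates are good,
or exactly the odd ones are. In the second case $c$ is called {\it alternating}.

Most of the paper is carried out under the following condition.

{\bf (F) The prime closed geodesics are $c_1,\dots,c_r$, and $\Delta_j=\hat i(c_j)>0$ for
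$1\le j\le r$.}

We then write $L_j$ for the length of $c_j$, and put $\rho_j=\Delta_j/L_j$.

{\bf Lemma 2.1.} {\it A bumpy metric on $M$ with finitely many prime closed geodesics
satisfies (F).}

{\bf Proof.} If $\hat i(c)=0$, then $i(c^m)=0$ for all $m$ by Corollary 4.2 of \cite{LLo}.
Together with (\ref{ineq}), this shows that only finitely many critical circles have index
$1$. If some $\Delta_j$ vanished, infinitely many would have index $0$. Then $\Lm$ would be
disconnected, which is false since $M$ is simply connected. \hfill\hb

Assume (F). Let $D$ be a $\Z_m$-invariant slice transverse to the orbit of $c_j^m$, and let
$D^-$ be the part of $D$ where $E<E(c_j^m)$. Denote by $K(c_j^m)$ the Poincar\'e polynomial,
in a variable $z$, of $H_*(D^-\cup\{c_j^m\},D^-)^{\Z_m}$. For $a>0$ put
$K_a=\sum_{mL_j=a}K(c_j^m)$.

{\bf Proposition 2.2.} (cf. \cite{GrM} and Sections 6 and 7 of \cite{Rad2}) {\it

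(i) The exponents of $K(c_j^m)$ lie between $i(c_j^m)$ and $i(c_j^m)+\nu(c_j^m)$, and
$K(c_j^m)(1)$ is bounded independently of $m$.

(ii) If $F$ is bumpy, then $K(c_j^m)=z^{i(c_j^m)}$ for good iterates, and $K(c_j^m)=0$ for
the others.

(iii) Let $t<a<t'$, and suppose that $[t,t']$ contains no critical value other than $a$. Then
$H_*(\Lm^{t'},\Lm^t)$ has the Poincar\'e polynomial $(1+z)K_a$. If $p\nmid m$ whenever
$mL_j=a$, the same holds for the Borel cohomology $H_G^*(\Lm^{t'},\Lm^t)$.}

Part (iii) is the Wang sequence of the tubular neighbourhood $S^1\times_{\Z_m}D$, which is a
mapping torus. When $p\nmid m$, the group $G$ acts freely on it, and the quotient is the
mapping torus of another generator of $\Z_m$.

Under (F), the family $t\mapsto H_i(\Lm^t)$ is a direct sum of interval modules, called
{\it bars} of degree $i$. Suppose such a bar begins at $b>0$ and ends at $e\le\infty$.
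By (\ref{ineq}) and Proposition 2.2, there are $j$ and, if $e<\infty$, also $l$ such that
\begin{equation}\label{ends}
-(n-1)\le i-\rho_jb\le n,\qquad -n\le i-\rho_le\le n-1.
\end{equation}

For a bumpy metric satisfying (F), the {\it Morse-type number} $M_i$ is the number of good
iterates of index $i$. These numbers are bounded, by (\ref{ineq}).

{\bf Proposition 2.3.} (cf. \cite{Rad1} and Section 3 of \cite{DuL}) {\it There is a power
series $U$ with non-negative coefficients such that $\sum M_iz^i=b(z)+(1+z)U(z)$, where}
$$ b(z)=\frac{z^{n-1}}{1-z^2}+\frac{z^{2(n-1)}}{1-z^{n-1}}\quad(n\mbox{ odd}),\qquad
   b(z)=\frac{z^{n-1}}{1-z^2}+\frac{z^{3(n-1)}}{1-z^{2(n-1)}}\quad(n\mbox{ even}). $$

\section{The structure of $H_*(\Lm;\F_p)$}

By the rational Hurewicz theorem there is a smooth map $S^n\to M$ of non-zero degree. For all
large $p$ it induces isomorphisms on the $\F_p$-homology of these manifolds, and hence of
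their based and free loop spaces. From now on $p$ is such a prime. Put
$$ d_k=k(n-1),\qquad \K=\N\ \ (n\mbox{ odd}),\qquad \K=2\N-1\ \ (n\mbox{ even}). $$
The Pontryagin ring is $H_*(\Om)=\F_p[x]$ with $\deg x=n-1$. In the Wang sequence of $\ev$, the
connecting map is the graded commutator with $x$. Hence $H_*(\Lm)$ has a basis
$$ 1,\quad A_k\in H_{d_k}(\Lm),\quad B_k\in H_{d_k+1}(\Lm)\qquad(k\in\K). $$
Here $A_k$ is the image of $x^k$, and the Gysin map $H_*(\Lm)\to H_{*-n}(\Om)$ sends $B_k$ to
$x^{k-1}$. All these classes have different degrees.

For $k\ge0$, let $Q_k=\tau_{\le d_k+1}C_*(\Lm)$ be the canonical truncation of the singular
complex. It is a quotient complex of $\F_p[G]$-modules, and the projection
$\pi_k:H_*(\Lm)\to H_*(Q_k)$ kills exactly the $A_j$ and $B_j$ with $j>k$. Borel homology of a
complex means hyperhomology of $G$. Let $e_i$ generate $H_i(BG)$, and define
$$ \lambda_i:H_{\le i}(\Lm)\to H_i^G(\Lm),\qquad \lambda_i(a)=\phi_{p*}(a\times e_{i-\deg a}). $$

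We use the localization theorem (cf. \cite{Bre}): for a finite-dimensional $G$-manifold, the
inclusion of the fixed set induces an isomorphism on $H_i^G$ for all large $i$. It also applies
to $\Lm^t$, by equivariant finite-dimensional approximation.

{\bf Lemma 3.1.} {\it For each $k\in\N$ there are a complex $\D_k$ of $\F_p[G]$-modules and an
equivariant chain map $f_k:\D_k\to C_*(\Lm)$ with the following properties.

(i) If $k\in\K$, then $f_k$ maps $H_*(\D_k)$ isomorphically onto the span of $A_k$ and $B_k$.
Otherwise $\D_k$ is acyclic.

(ii) If $p\nmid k$, then $H_i^G(\D_k)=0$ for large $i$.

(iii) For large $i$ there is an isomorphism $H_*(\D_k)\to H_i^G(\D_{pk})$ whose composition
with $f_{pk*}$ is $\lambda_if_{k*}$.}

{\bf Proof.} Let $\sigma:S^{n-1}\to\Om$ be the adjoint of the map $S^n\to M$. Put
$$ Z_k=\big(\R\times(S^{n-1})^k\big)\big/\big((s+1/k,v_1,\dots,v_k)\sim(s,v_2,\dots,v_k,v_1)\big). $$
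The circle acts by translating $s$. Define the equivariant map $f_k:Z_k\to\Lm$ by letting
$f_k(s,v)$ be the concatenation $\sigma(v_1)*\cdots*\sigma(v_k)$, rotated by $s$.

For $S\subset\Z/k$, let $g_S$ replace the coordinates $v_i$, $i\in S$, by a fixed base point. The
operator $\Pi_k=\sum_S(-1)^{|S|}g_{S*}$ on the singular chains of $\R\times(S^{n-1})^k$ is an
idempotent chain map. It commutes with translations and deck transformations, so it descends
to $C_*(Z_k)$. Let $\D_k$ be its image.

(i) On $H_*((S^{n-1})^k)$, the operator $\Pi_k$ is the projection onto the top class. The cyclic
shift acts on this class by $(-1)^{(n-1)(k-1)}$. By the Wang sequence, $\D_k$ is acyclic for
$k\notin\K$. For $k\in\K$, its homology is spanned by the fundamental classes of the fibre and
of $Z_k$. The first one maps to $A_k$. For the second we may assume $M=S^n$. The preimage of a
generic point under $\ev\circ f_k$ is a copy of $(S^{n-1})^{k-1}$ representing $\pm x^{k-1}$.
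So the second class maps to a non-zero multiple of $B_k$.

(ii) If $p\nmid k$, then $G$ acts freely on $Z_k$.

(iii) The map $\iota(s,v)=(s/p,v,\dots,v)$ identifies $Z_k$ with the fixed set of $G$ in $Z_{pk}$,
and $f_{pk}\iota=\phi_pf_k$. Let $G$ act trivially on $Z_k$. Then
$\iota_*:H_i^G(Z_k)\to H_i^G(Z_{pk})$ is an isomorphism for large $i$. It suffices to show that
it intertwines $\Pi_k$ and $\Pi_{pk}$.

The terms of $\Pi_{pk}\iota_*$ whose set $S\subset\Z/pk$ is invariant under the shift by $k$ add
up to $\iota_*\Pi_k$. Let ${\cal S}$ be the collection of the other sets. Let
$\tilde Z\to Z_k$ be the finite covering with fibre ${\cal S}$ whose monodromy is the shift by
one. The remaining terms form the composition of the transfer $C_*(Z_k)\to C_*(\tilde Z)$,
weighted by $(-1)^{|S|}$, with the map induced by $(s,v,S)\mapsto g_S\iota(s,v)$. Both maps are
equivariant if $G$ acts on $\tilde Z$ through the shift of $S$ by $k$. This action is free,
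so $H_i^G(\tilde Z)=0$ for large $i$. \hfill\hb

{\bf Proposition 3.2.} {\it (i) The homotopy fibre of $Q_k\to Q_{k-1}$ is acyclic if $k\notin\K$.
If $k\in\K$, its homology has the Poincar\'e polynomial $(1+z)z^{d_k}$. If in addition
$p\nmid k$, the same holds for its Borel cohomology.

(ii) Let $W\subset H_*(\Lm)$ be a finite-dimensional graded subspace. For large $i$ there is an
isomorphism $H_i^G(Q_k)\cong H_*(Q_{[k/p]})$ under which the map $W\to H_i^G(Q_k)$ induced by
$\lambda_i$ becomes $\pi_{[k/p]}$.}

{\bf Proof.} A constant loop and the maps $f_j$ give an equivariant quasi-isomorphism
$\F_p\oplus\bigoplus_{j\le k}\D_j\to Q_k$. For $j>k$, the homology of $\D_j$ lies in degrees above
$d_k+1$, so $\D_j\to Q_k$ vanishes in the derived category. Now (ii) follows from Lemma 3.1,
because $j\in\K$ if and only if $pj\in\K$.

The fibre in (i) is quasi-isomorphic to $\D_k$. For $k\in\K$ its Borel spectral sequence has two
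adjacent rows, each equal to $H^*(BG)$. If $p\nmid k$, the limit vanishes in high degrees. Then
the differential is an isomorphism wherever possible, and two classes of degrees $d_k$ and
$d_k+1$ remain. \hfill\hb

\section{Uniform estimates for the length filtration}

In this section $F$ is arbitrary. We prove the following two results.

{\bf Theorem 4.1.} {\it There are $\rho,C>0$, depending on $F$ and $p$, such that for all $t>0$
the following holds.

(i) If $i>\rho t+C$, then $H_i(\Lm^t)\to H_i(\Lm^{t+C})$ is zero.

(ii) If $i<\rho t-C$, then $H_i(\Lm^t)\to H_i(\Lm)$ is onto, and its kernel vanishes in
$H_i(\Lm^{t+C})$.}

{\bf Theorem 4.2.} {\it There is $\ep_0>0$, depending only on $F$, with the following property.
Let $k\in2\N$, $0<6(n+2)\eta\le\ep_0$ and $s\ge3\eta$. Suppose that $B_{k+1}$ comes from
$H_*(\Lm^{s+\eta})$, that $A_{k-1}$ does not come from $H_*(\Lm^{s-\eta})$, and that
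$[s+\eta,s+6(n+2)\eta]$ contains no critical value. Then for $t$ in this interval, the map
$H_*(\Lm^t)\to H_*(Q_k)$ is onto and has a one-dimensional kernel.}

Choose $\ep_0$ well below the injectivity radius, and so small that all closed forward and
backward balls of radius at most $\ep_0$ are strictly convex \cite{Whi}. Fix $0<\ep\le\ep_0$ and put
$$ \Lm_N=\{(x_0,\dots,x_N)\in M^{N+1}\,|\,x_N=x_0,\ \dist(x_{i-1},x_i)\le\ep\}. $$
Let $\Om_N=\Om_N(q)$ be the subset where $x_0=q$. Repeating $x_0$ embeds $\Lm_N$ in $\Lm_{N+1}$. For
these compact spaces we use sheaf cohomology. There are maps
\begin{equation}\label{comp}
\Lm^{(N-1)\ep}\longrightarrow\Lm_N\longrightarrow\Lm^{(N+1)\ep}.
\end{equation}
The first cuts a loop into $N$ arcs carrying equal parts of $\int(F(\dot\gamma)+\ep)$. The second
forms the broken geodesic. By the usual shortening and reparametrization homotopies, their
compositions in both orders are homotopic to the inclusions. The maps and the homotopies
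preserve base points. In particular $H^i(\Om)=\varprojlim H^i(\Om_N)$.

We work in the bounded derived category of sheaves of $\F_p$-vector spaces on $M$ (cf. \cite{KaS}).
Let $\k$ be the constant sheaf and $\delta$ the skyscraper sheaf at $q$. Let $q_1,q_2$ be the two
projections of $Z=\{(x,y)\,|\,\dist(x,y)\le\ep\}$ to $M$. Both are bundles of closed balls. Put
$$ \Phi X=Rq_{2*}q_1^{-1}X. $$
Restriction to the diagonal gives a natural transformation $\chi:\Phi\to{\rm id}$. It is an
isomorphism on $\k$, and it induces an isomorphism on $H^*(M;X)$ for every $X$. The two
transformations $\Phi\chi,\chi\Phi:\Phi^2\to\Phi$ agree. Indeed, they are induced by the maps
$(x,y)\mapsto(x,x,y)$ and $(x,y)\mapsto(x,y,y)$, which are homotopic over $M\times M$ along
minimal geodesics. By proper base change, the stalk of $\Phi^N\delta$ at $q$ has cohomology
$H^*(\Om_N)$, and $\chi$ induces the restriction maps.

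{\bf Lemma 4.3.} {\it The functor $\Phi$ is fully faithful. If $N\ep\le\ep_0$, then $\Om_N$ is acyclic.}

{\bf Proof.} A non-empty intersection of small balls is convex, hence contractible. By induction,
$\Phi^N\delta$ is the constant sheaf on the closed forward ball of radius $N\ep$ about $q$, as long
as $N\ep\le\ep_0$. This gives the second assertion.

The right adjoint $\Psi=Rq_{1*}q_2^!$ of $\Phi$ has as its kernel the constant sheaf on the interior of
$Z$, shifted by $n$. Let $B$ and $B'$ be the closed forward $\ep$-balls about $x$ and $x'$. The kernel of
$\Psi\Phi$ has at $(x',x)$ the stalk cohomology $H^{*+n}(B'\cap B,B'\cap\partial B)$. On the diagonal
this gives the orientation sheaf, which is constant. We claim that it vanishes for $x\ne x'$. Then
$\Psi\Phi\cong{\rm id}$, which implies that $\Phi$ is fully faithful (Lemma A1.1.1 of \cite{Joh}).

We may assume $B'\cap B\ne\emptyset$, and must show that $B'\cap\partial B$ is acyclic. It is not
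empty. Otherwise $B'$ would lie in the interior of $B$, whereas the geodesic from $x$ through $x'$
meets $\partial B$ inside $B'$.

Put $f=\dist(x',\cdot)$ and $g=\dist(x,\cdot)$. Let $y\in B'\cap\partial B$, $y\neq x'$, be a critical
point of $f|_{\partial B}$, so that $df=\mu\,dg$ at $y$ with $\mu\ne0$. If $\mu>0$, then $\mu=1$, since
both covectors have dual norm one. So $x'$ lies on the minimal geodesic from $x$ to $y$. By the
triangle inequality, $y$ is the strict global minimum of $f|_{\partial B}$. If $\mu<0$, the same is true.
For if $f(y')\le f(y)$ at another point $y'\in\partial B$, then by strict convexity both $df$ and $dg$
are negative on the initial velocity of the geodesic from $y$ to $y'$. Thus $B'\cap\partial B$ is a
sublevel set of $f|_{\partial B}$ with no critical point other than the strict minimum. Hence it is
acyclic. \hfill\hb

Say that $X$ has {\it type} $d$ if $H^*(M;X)$ is one-dimensional and lies in degree $d$. A generator,
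the {\it global class}, is a morphism $\k[-d]\to X$. Its cone $X^\sharp$ has type $d+n-1$. Call a
morphism between objects of type $d$ {\it essential} if it is non-zero on $H^d(M;\cdot)$. An essential
morphism $X\to Y$ extends to an essential morphism $X^\sharp\to Y^\sharp$. The functor $\Phi$ preserves
types and essential morphisms, and $\Phi(X^\sharp)\cong(\Phi X)^\sharp$.

Put $\G_0=\delta$ and $\G_{j+1}=\G_j^\sharp$. Then $\G_j$ has type $d_j$, and there are triangles
\begin{equation}\label{tri}
\k[-d_j]\longrightarrow\Phi^N\G_j\longrightarrow\Phi^N\G_{j+1}\longrightarrow\k[1-d_j],
\end{equation}
compatible with $\chi$. Let $V_{N,j}^*$ be the stalk cohomology of $\Phi^N\G_j$ at $q$. The map
$V^i_{N,j}\to V^i_{N,j+1}$ is injective for $i\ne d_j$, and bijective for $i\ne d_j,d_j-1$. So the
global class of $\Phi^N\G_j$ has a germ
$$ \gamma_{N,j}\in V_{N,j}^{d_j}=H^{d_j}(\Om_N). $$
Let $b_j=b_j(q)$ be the least $N\ge0$ with $\gamma_{N,j}\ne0$. Since $\Hom(X,\delta[-d])$ is dual
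to $H^d(X_q)$, an essential morphism $\Phi^N\G_j\to\delta[-d_j]$ exists if and only if $N\ge b_j$.

{\bf Lemma 4.4.} {\it (i) If $0\le N\le b_{j-1}-2$, there is an essential morphism
$\delta[-d_j]\to\Phi^N\G_j$.

(ii) The number $b_j$ is finite. It is the least $N$ for which $H^{d_j}(\Om)\to H^{d_j}(\Om_N)$ is
non-zero.

(iii) There is $\beta>0$ such that $b_j(q)-j\beta$ is bounded, uniformly in $j$ and $q$.}

{\bf Proof.} (i) We have $\gamma_{N+1,j-1}=0$. This means that the global class of $\Phi^N\G_{j-1}$
vanishes on the closed backward $\ep$-ball about $q$, hence on its interior $O$. By (\ref{tri}), there
is a class in $H^{d_{j-1}-1}(O;\Phi^N\G_j)$ whose image under the connecting map is $1\in H^0(O)$.
Regard it as a morphism $\k_O\to\Phi^N\G_j[d_{j-1}-1]$, and compose it with the generator
$\delta\to\k_O[n]$ of $H^n_{\{q\}}(O)$. We obtain $\delta\to\Phi^N\G_j[d_j]$. Followed by the
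connecting map, this gives the generator of $H^n(M)$. So it is essential.

(ii) The object $\Phi^N\G_1$ computes the relative cohomology of the endpoint map on chains starting
at $q$. Hence $\gamma_{N,1}$ is the restriction to $\Om_N$ of the cohomology suspension of the
generator of $H^n(M)$. This suspension generates $H^{n-1}(\Om)$, so $b_1<\infty$.

Applying $\sharp$ repeatedly to an essential morphism $\Phi^{b_j}\G_j\to\delta[-d_j]$ gives an essential
morphism $\Phi^{b_j}\G_{j+l}\to\G_l[-d_j]$. Therefore
\begin{equation}\label{sub}
b_{j+l}\le b_j+b_l,
\end{equation}
and all $b_j$ are finite. The germs $\gamma_{N,j}$ thus define a non-zero element of the
one-dimensional space $H^{d_j}(\Om)$. This proves (ii).

(iii) Since $\Om_N$ has cohomological dimension at most $nN$, we have $b_j\ge d_j/n$. By (\ref{sub}),
the limit $\beta=\lim b_j/j$ exists, $\beta>0$, and $b_j\ge j\beta$.

Let $j$ be so large that $N=b_{j-1}-2\ge0$, and let $l\ge1$. By (i) there is an essential morphism
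$\G_l[-d_j]\to\Phi^N\G_{j+l}$. Put $N'=\max(N,b_{j+l})$. Apply $\Phi^{N'-N}$ and compose with an essential
morphism $\Phi^{N'}\G_{j+l}\to\delta[-d_{j+l}]$. This shows $b_l\le N'-N$. As $b_l\ge1$, we get
$b_{j+l}\ge b_l+b_{j-1}-2$. Taking $l=j,2j,\dots$ gives $j\beta\ge b_{j-1}-2$.

Finally, by (ii) and conjugation with a path of bounded length, $b_j(q)-b_j(q')$ is bounded
independently of $j$, $q$ and $q'$. \hfill\hb

{\bf Lemma 4.5.} {\it Let $j\ge1$, and let $N_0$ and $m\le m'$ be non-negative integers such that
\begin{equation}\label{hyp}
N_0\le b_{j-1}(q)-2,\qquad N_0+m\ge b_j(q),\qquad
{\rm rank}\,\big(H^0(\Om_{m'})\to H^0(\Om_m)\big)=1.
\end{equation}
Then for $N\ge N_0+m'$, the map $H^{\le d_j}(\Om)\to H^*(\Om_N)$ is injective. If $W_N$ is its
cokernel, the restriction $W_{N+m'}\to W_N$ factors through the reduced cohomology
$\tilde H^{*-d_j}(\Om_{N-N_0})$.}

{\bf Proof.} If $X$ has type $d$, then by Verdier duality $\Hom(X,\k[i-d])$ vanishes for $i\ne n$.
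Also $H^i(M;\G_{l+1})=0$ for $i=d_l$ and $i=d_l-1$. So (\ref{tri}) gives isomorphisms
$$ \Hom(\Phi^m\G_l,\G_l)\ \cong\ \Hom(\Phi^m\G_l,\G_{l+1})\ \cong\ \Hom(\Phi^m\G_{l+1},\G_{l+1}). $$
They commute with precomposition by $\chi$, and take $\chi^m$ to $\chi^m$. For $l=0$ the left side is dual
to $H^0(\Om_m)$. By the last condition in (\ref{hyp}), it follows that $w\chi^{m'-m}$ is a scalar
multiple of $\chi^{m'}$ for every $w:\Phi^m\G_j\to\G_j$.

By the first two conditions there are essential morphisms
$$ \Phi^{N_0+m}\G_j\longrightarrow\delta[-d_j]\longrightarrow\Phi^{N_0}\G_j. $$
By Lemma 4.3 their composition has the form $\Phi^{N_0}w$. It is essential, so the scalar above is
not zero. Therefore
\begin{equation}\label{fact}
\chi^{m'}:\Phi^{N_0+m'}\G_j\to\Phi^{N_0}\G_j\ \mbox{ factors through }\delta[-d_j]\mbox{ by essential morphisms.}
\end{equation}

We claim that $b_l\le N_0+m'$ for all $l<j$. Otherwise some class in $V^{d_l-1}_{N_0+m',l+1}$ has a
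non-zero image under the connecting map of (\ref{tri}). Its restriction to $V_{N_0,l+1}$ is then
non-zero, and stays non-zero in $V_{N_0,j}$. But by (\ref{fact}), the map $V_{N_0+m',j}\to V_{N_0,j}$
vanishes outside the degree $d_j$.

Hence for $N\ge N_0+m'$ all germs $\gamma_{N,0},\dots,\gamma_{N,j}$ are non-zero. This is the asserted
injectivity, and by (\ref{tri}) we have $W_N=V_{N,j}/\F_p\gamma_{N,j}$. Now apply $\Phi^{N-N_0}$ to
(\ref{fact}), take stalks at $q$, and divide by the germs of the global classes. \hfill\hb

Let ${\cal R}_j=\tau_{\le d_j}R\,\ev_*\F_p$. Its cohomology sheaves are constant, with stalks
$H^{\le d_j}(\Om)$. The map $H^i(M;{\cal R}_j)\to H^i(\Lm)$ is an isomorphism for $i\le d_j+n-2$. By the
hypercohomology spectral sequence, the remaining part of $H^*(M;{\cal R}_j)$ is one-dimensional and lies
in degree $d_j+n$.

{\bf Lemma 4.6.} {\it Suppose that (\ref{hyp}) holds for every $q\in M$. Put $N=N_0+m'$ and
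$N^+=N+(n+1)m'$. Let $i<d_j$ or $i>d_j+n(n+2)m'+n+1$. Then $H^i(M;{\cal R}_j)\to H^i(\Lm_{N^+})$ is
injective, and the image of $H^i(\Lm_{N^+})\to H^i(\Lm_N)$ lies in the image of $H^i(M;{\cal R}_j)$.
If $(n+2)m'\ep\le\ep_0$, this holds for all $i$.}

{\bf Proof.} Let ${\cal C}_l$ be the cone of the morphism from ${\cal R}_j$ to the direct image of the
constant sheaf under $\Lm_l\to M$. For $l=N,N+m',\dots,N^+$, its stalk cohomology at $q$ is $W_l$. Choose
morphisms ${\cal C}_{l+m'}\to{\cal C}_l$ completing the restriction maps and the identity of ${\cal R}_j$
to morphisms of triangles. By Lemma 4.5, they vanish on the cohomology sheaves of degree outside
$[d_j,d_j+n(n+2)m']$. By Lemma 4.3, they vanish on all cohomology sheaves if $(n+2)m'\ep\le\ep_0$.

The hypercohomology spectral sequence on $M$ has $n+1$ columns. So the composition of these $n+1$ morphisms
is zero on $H^{i-1}(M;\cdot)$ and on $H^i(M;\cdot)$. The two assertions now follow from the long exact
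sequences. \hfill\hb

{\bf Proof of Theorem 4.1.} Take $\ep=\ep_0$ and $\rho=(n-1)/(\beta\ep)$. For large $j$ put
$N_0=\min_qb_{j-1}(q)-2$. By Lemma 4.4, a single $m$ satisfies the second condition in (\ref{hyp}) for all
$j$ and $q$. Since $M$ is compact and simply connected, a single $m'$ satisfies the third.

Given a large $t$, choose $j$ such that $(N-1)\ep\ge t$ and $N\ep-t$ is bounded. Then $d_j-\rho t$ is
bounded. By (\ref{comp}), the inclusion $\Lm^t\subset\Lm^{t+C}$ factors up to homotopy through
$\Lm_N\to\Lm_{N^+}$, with $C$ independent of $t$. We dualize Lemma 4.6. In high degrees
$H^i(M;{\cal R}_j)=0$, which gives (i). For $i<d_j$ we have $H^i(M;{\cal R}_j)=H^i(\Lm)$. This gives the
assertion on the kernel in (ii), and the surjectivity of $H_i(\Lm^{t+C})\to H_i(\Lm)$. Enlarging $C$
gives the stated form, and also covers bounded values of $t$. \hfill\hb

{\bf Proof of Theorem 4.2.} Take $\ep=\eta$ and put $J=[s/\eta]$. The map $\ev$ is a submersion on the
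open set $\Lm^{s+\eta}$. By the Gysin map, $x^k$ comes from $\Om_q^{s+\eta}$ for every $q$. On the other
hand, $x^{k-1}$ does not come from $\Om_q^{s-\eta}$, since it maps to $A_{k-1}$. By (\ref{comp}) and
Lemma 4.4(ii),
$$ b_k(q)\le J+3,\qquad b_{k-1}(q)\ge J-1\qquad\forall\,q\in M. $$
So (\ref{hyp}) holds with $j=k$, $N_0=J-3$ and $m=m'=6$, and Lemma 4.6 applies in all degrees. Both
$(N-1)\eta$ and $(N^++1)\eta$ lie in the given interval. Hence the composition
$$ \Lm^{(N-1)\eta}\to\Lm_N\to\Lm_{N^+}\to\Lm^{(N^++1)\eta} $$
is a homology isomorphism. Lemma 4.6 then shows that $H^*(M;{\cal R}_k)\to H^*(\Lm^t)$ is an isomorphism.
As $H_i(\Lm)=0$ for $d_k+1<i\le d_k+n-2$, the description of $H^*(M;{\cal R}_k)$ above gives the
result. \hfill\hb

{\bf Corollary 4.7.} {\it Assume (F). The finite bars have bounded length. For the infinite bars, with
degree $i$ and beginning $b$, the difference $i-\rho b$ is bounded. Moreover
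$\rho\in\{\rho_1,\dots,\rho_r\}$.}

{\bf Proof.} For a finite bar of length greater than $C$ which ends at $e$, Theorem 4.1 gives
$\rho(e-C)-C\le i\le\rho b+C$. For an infinite bar it gives $|i-\rho b|\le C$. The last assertion follows from
(\ref{ends}), since there are infinite bars of arbitrarily high degree. \hfill\hb

\section{A Smith inequality and the periodicity of Morse-type numbers}

Assume (F) in this section. By Corollary 4.7, there are infinitely many primes with the same $\rho$.
From now on $p$ is one of them, and we put
$$ \alpha=\frac{n-1}{\rho},\qquad \Sigma=\alpha\N\cup L_1\N\cup\dots\cup L_r\N. $$
Call $a\in\Sigma$ {\it prime to $p$} if $a\notin p\Sigma$. Let $Y^{t,k}$ be the homotopy fibre of
$C_*(\Lm^t)\to Q_k$. It is a complex of $\F_p[G]$-modules, and
\begin{equation}\label{Y}
H_i(Y^{t,k})\cong\ker\big(H_i(\Lm^t)\to H_i(Q_k)\big)\oplus{\rm coker}\big(H_{i+1}(\Lm^t)\to H_{i+1}(Q_k)\big).
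\end{equation}
For positive $t\notin\Sigma$ put $Y^t=Y^{t,[t/\alpha]}$. Let $P_t$ be its Poincar\'e polynomial, and let
$T(t)=P_t(1)$. Both are locally constant outside $\Sigma$.

{\bf Lemma 5.1.} {\it The function $T$ is bounded. For large $t$, each exponent of $P_t$ is within $n$ of one
of the numbers $\rho_jt$.}

{\bf Proof.} Let $k=[t/\alpha]$, so that $\rho t-(n-1)<d_k\le\rho t$. By (\ref{Y}), $\dim H_i(Y^t)$ counts
three kinds of bars:

(a) finite bars of degree $i$ containing $t$;

(b) infinite bars of degree $i>d_k+1$ beginning before $t$;

(c) infinite bars of degree $i+1\le d_k+1$ beginning after $t$.

By Corollary 4.7, all of them begin within a bounded distance of $t$. So their number is bounded, by
Proposition 2.2.

Let $t$ be large. In case (a), the two ratios in (\ref{ends}) must be equal, since the bar has bounded length.
This gives $|i-\rho_jt|\le n$. In cases (b) and (c), the ratio $\rho_j$ in (\ref{ends}) must be $\rho$. Then one
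of the two bounds in $|i-\rho t|\le n$ follows from (\ref{ends}), and the other from the inequality on the
degree. \hfill\hb

{\bf Lemma 5.2.} {\it For $t\notin\Sigma$ we have $T(t)\ge T(t/p)$. If equality holds, then $H_G^*(Y^t)$ has
the Poincar\'e series $P_t/(1-z)$, and multiplication by a generator $u$ of $H^2(BG)$ is injective on it.}

{\bf Proof.} Note that $t/p\notin\Sigma$. Put $k=[t/\alpha]$, so that $[k/p]=[t/(p\alpha)]$. By the localization
theorem and Proposition 3.2(ii), for every large $i$ the map $H_i^G(\Lm^t)\to H_i^G(Q_k)$ is isomorphic to
$H_*(\Lm^{t/p})\to H_*(Q_{[k/p]})$. The long exact sequence gives $\dim H_i^G(Y^t)=T(t/p)$ for large $i$.

Consider the spectral sequence $H^*(G;H^*(Y^t))\Rightarrow H_G^*(Y^t)$. In each large total degree its second page
has dimension at most $T(t)$, with equality only if $G$ acts trivially on $H^*(Y^t)$. This proves the inequality.
If equality holds, the second page is $H^*(BG)\otimes H^*(Y^t)$, which is free over $\F_p[u]$. The first non-zero
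differential would be $\F_p[u]$-linear, hence non-zero in arbitrarily high degrees. So the spectral sequence
degenerates. \hfill\hb

For $a\in\Sigma$, put $S_a=z^{d_k}$ if $a=k\alpha$ with $k\in\K$, and $S_a=0$ otherwise. We write $P_{a\pm}$ and
$T(a\pm)$ for the values just above and just below $a$.

{\bf Proposition 5.3.} {\it There are arbitrarily long open intervals $J$, arbitrarily far from $0$, such that $T$
is equal to its maximum on $J\setminus\Sigma$, and every $a\in J\cap\Sigma$ prime to $p$ satisfies}
\begin{equation}\label{jump}
P_{a+}-P_{a-}=(z-z^{-1})(K_a-S_a),\qquad 2K_a(1)\le T(a+)+T(a-)+2S_a(1).
\end{equation}

{\bf Proof.} Let $T$ attain its maximum on a bounded open interval $I$ disjoint from $\Sigma$. Put $J=p^lI$ with
$l\ge1$. By Lemma 5.2, $T(t)=T(t/p)=\max T$ for all $t\in J\setminus\Sigma$.

Take $t<a<t'$ close to $a$, and put $Y'=Y^{t,[t'/\alpha]}$. There are maps $Y'\to Y^t$ and $Y'\to Y^{t'}$. By
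Propositions 3.2(i) and 2.2(iii), their cones have the Poincar\'e polynomials $(1+z)S_a$ and $(1+z)K_a$, both in
ordinary and in Borel cohomology. The statement for ordinary cohomology gives the inequality in (\ref{jump}).

The Borel cohomology of each cone is $u$-torsion. By Lemma 5.2, it maps to zero in $H_G^*(Y^t)$ and in
$H_G^*(Y^{t'})$ respectively. So the two long exact sequences split into short ones. They give two expressions
for the Poincar\'e series of $H_G^*(Y')$:
$$ \frac{P_t}{1-z}+\frac{1+z}{z}\,S_a=\frac{P_{t'}}{1-z}+\frac{1+z}{z}\,K_a. $$
This is the identity in (\ref{jump}). \hfill\hb

{\bf Lemma 5.4.} {\it Let $X>\eta>0$ and $\omega_1,\dots,\omega_h\in\R$ be given, and let $p$ be large. Then there
are arbitrarily large $s$ with the following properties.

(i) The distance from $s$ to each of $2p\alpha\Z,2pL_1\Z,\dots,2pL_r\Z$ is less than $\eta$, and
$\|s\omega_l\|<\eta$ for all $l$.

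(ii) The interval $[s,s+X]$ lies in an interval $J$ of Proposition 5.3, and (\ref{jump}) holds for all
$a\in\Sigma\cap[s+\eta,s+X]$.}

{\bf Proof.} The numbers satisfying (i) are the return times of a linear flow on a torus to a neighbourhood of the
origin. So they have bounded gaps, and we can choose $s$ with $[s,s+X]\subset J$. If
$p\min(\alpha,L_1,\dots,L_r)>X+\eta$, then $[s+\eta,s+X]$ does not meet $p\Sigma$. \hfill\hb

{\bf Theorem 5.5.} {\it Let $F$ be a bumpy metric on $M$ with finitely many prime closed geodesics. Then
$M_{i+2(n-1)}=M_i$ for all large $i$.}

{\bf Proof.} Fix $\sigma\in\{\rho_1,\dots,\rho_r\}$. Let $M_i^\sigma$ count the good iterates of index $i$ of those
$c_j$ with $\rho_j=\sigma$. Put $S_i^\sigma=1$ if $\sigma=\rho$ and $i=d_k$ for some $k\in\K$, and $S_i^\sigma=0$
otherwise. The sequence $S_i^\sigma$, $i>0$, has period $2(n-1)$. So it suffices to prove
\begin{equation}\label{per}
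M_i^\sigma-S_i^\sigma=M_{i+2}^\sigma-S_{i+2}^\sigma\qquad\forall\,i>2n.
\end{equation}

Fix $i>2n$. Apply Lemma 5.4 with $X=(i+2n+3)/\sigma$ and a small $\eta$. As the numbers $\omega$, take
$\sigma/(2n-2)$ and all quotients $\theta/L_j$, where $\theta$ occurs in (\ref{iter}) for $c_j$. Then $\sigma s$ is
close to a multiple $d$ of $2(n-1)$, and $s/L_j$ is close to an even integer $m_j$. All $\|m_j\theta\|$ are small.
If $\rho_j=\sigma$, then $m_j\Delta_j$ is close to $d$. Hence for small $\eta$, (\ref{iter}) gives
$$ i(c_j^{m_j+m})=d+i(c_j^m)\qquad\mbox{if }\rho_j=\sigma\mbox{ and }0<m\Delta_j\le i+2n. $$
By (\ref{ineq}), this range of $m$ accounts for all iterates of $c_j$ with index $i$, $i+2$, $d+i$ or $d+i+2$.
As $m_j$ is even, goodness is preserved. So it suffices to prove (\ref{per}) with $d+i$ in place of $i$.

Choose $t,t'\notin\Sigma$ close to $s+(i-2n)/\sigma$ and $s+(i+2n+2)/\sigma$. Sum the identity in (\ref{jump}) over
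all $a\in\Sigma\cap(t,t')$, and compare the coefficients of $z^{d+i+1}$. Since $s$ is as large as we please, terms
belonging to a ratio other than $\sigma$ have exponents far from $d$. By Lemma 5.1, the coefficient in
$P_{t'}-P_t$ is zero. By (\ref{ineq}), every iterate counted by $M^\sigma_{d+i}$ or $M^\sigma_{d+i+2}$ has its length
in $(t,t')$. The same holds for the values $k\alpha$ counted by $S^\sigma_{d+i}$ or $S^\sigma_{d+i+2}$. So by
Proposition 2.2(ii), the coefficient on the right side is
$$ (M^\sigma_{d+i}-S^\sigma_{d+i})-(M^\sigma_{d+i+2}-S^\sigma_{d+i+2}). $$
This proves (\ref{per}). \hfill\hb

\section{A mean index inequality}

In this section $F$ is bumpy and satisfies (F). Call $c_j$ {\it positive} if $i(c_j)\equiv n-1\pmod2$, and
{\it negative} otherwise. Put $w_j=1/2$ if $c_j$ is alternating, and $w_j=1$ if not. Let $\sigma_+$ and $\sigma_-$
be the sums of $w_j/\Delta_j$ over the positive and the negative $c_j$. Put
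$$ \sigma_0=\frac{\kappa}{2(n-1)}>\frac12. $$

{\bf Proposition 6.1.} {\it We have $\sigma_+-\sigma_-=\sigma_0$, and}
$$ r\ \ge\ \kappa+\sum_{c_j\ {\rm negative}}2w_j\Big(1-\frac1{\Delta_j}\Big). $$

The identity is that of Rademacher \cite{Rad1}. For an inequality of the same kind on star-shaped
hypersurfaces, obtained by another method, see \cite{FaZ}.

{\bf Proof.} Put $z=e^{-y}$ and let $y\downarrow0$. By Weyl's theorem, the bounded sequence $i(c_j^m)-m\Delta_j$ in
(\ref{iter}) has mean zero along all $m$, and also along the odd $m$. Hence
$$ \sum_{c_j^m\ {\rm good}}z^{i(c_j^m)}=\sum_{c_j^m\ {\rm good}}e^{-ym\Delta_j}+o(1). $$
This equals $1/(y\Delta_j)-1/2+o(1)$ if $c_j$ is not alternating, and $1/(2y\Delta_j)+o(1)$ if it is.

Let $M^\pm(z)$ and $U^\pm(z)$ be the parts of $\sum M_iz^i$ and of $U(z)$ with exponents congruent to $n-1$ and to $n$
respectively. Let $N_\pm$ be the numbers of positive and of negative $c_j$ which are not alternating. Then
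$$ M^\pm(z)=\frac{\sigma_\pm}{y}-\frac{N_\pm}{2}+o(1),\qquad b(z)=\frac{\sigma_0}{y}-\frac\kappa2+o(1). $$
All exponents of $b$ are congruent to $n-1$. So Proposition 2.3 gives $M^+-b=U^++zU^-$ and $M^-=U^-+zU^+$. These
series have bounded coefficients. For $0<z<1$ we obtain
$$ (M^+-b)-zM^-=(1-z^2)U^+\ge0,\qquad M^--z(M^+-b)=(1-z^2)U^-\ge0. $$
The terms of order $1/y$ give $\sigma_+-\sigma_0=\sigma_-$. The constant term of the second inequality then gives
$N_+\ge\kappa+N_--2\sigma_-$. Adding the number of negative $c_j$ to both sides proves the assertion. \hfill\hb

{\bf Lemma 6.2.} {\it Let $c$ be one of the $c_j$, with mean index $\Delta$. Let $g(i)$ be the number of its good
iterates of index $i$. If $g$ is eventually periodic, then $i(c^m)=m\Delta$ for every good iterate.}

{\bf Proof.} The average of $g$ is $w_j/\Delta$, so $\Delta$ is rational. We may assume $h\ge1$ in (\ref{iter}). Put
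$\theta=(\theta_1,\dots,\theta_h)\in(\R/\Z)^h$ and $\varphi(x)=\sum_l(1-2\{x_l\})$. Choose $N\in2\N$ such that $N\Delta$ is
a multiple of the period of $g$, and the closure ${\bf T}$ of $\Z N\theta$ is connected. Fix a good iterate $c^{m_0}$,
and put $X=m_0\theta+{\bf T}$.

Each coordinate $x_l$ maps ${\bf T}$ onto the circle. So $\varphi$ has mean zero on $X$. The set $X\cap\{x_l=0\}$ is a
finite union of cosets of a subtorus of codimension one. We call these cosets {\it walls}. On the dense set
$m_0\theta+\N N\theta$, the values of $\varphi$ lie in $\Z-m_0\Delta$. Hence $\varphi$ is locally constant on $X$ away
from the walls. The point $m_0\theta$ lies on no wall. So it suffices to show that $\varphi$ does not jump across a wall,
since then $\varphi(m_0\theta)=0$.

Suppose that $\varphi$ jumps across an open part of a wall $V$, say $V\subset\{x_1=0\}$. If a coordinate $x_l$ is constant
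on $V$, then its value there is rational. Indeed, in that case $ax_l=bx_1$ on ${\bf T}$ for some integers $a\ne0$ and $b$.
So $a\theta_l-b\theta_1$ is rational, and $ax_l=m_0(a\theta_l-b\theta_1)$ on $V$. As the $\theta_l$ are irrational, it follows
that for a generic point $x$ of this open part, no coordinate of $x+m\theta$ vanishes for $0<|m|\le2h/\Delta$.

Choose large $m_1,m_2\in m_0+N\N$ such that $m_1\theta$ and $m_2\theta$ are very close to $x$ and lie on opposite sides
of $V$. Put $d=(m_2-m_1)\Delta$. By (\ref{iter}),
$$ i(c^{m_2+m})=i(c^{m_1+m})+d $$
holds for $0<|m|\le2h/\Delta$, and fails for $m=0$. Put $i=i(c^{m_1})$. Again by (\ref{iter}), an iterate $c^{m_1+m}$ of
index $i$, or an iterate $c^{m_2+m}$ of index $i+d$, must have $|m|\le2h/\Delta$. Since $m_2-m_1$ is even, we obtain
$g(i)=g(i+d)+1$. This is impossible, because $d$ is a multiple of the period. \hfill\hb

\section{Proofs of the main theorems}

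{\bf Proof of Theorems 1.2 and 1.3.} Suppose that $F$ is bumpy and has $r<\kappa$ prime closed geodesics. By Lemma 2.1,
condition (F) holds. By Proposition 6.1, some negative $c_j$ has $0<\Delta_j<1$. This is the last assertion of
Theorem 1.3.

{\bf Step 1.} {\it At least two of the $c_j$ are negative.}

Otherwise all good iterates of index congruent to $n$ modulo $2$ belong to the geodesic $c_j$ just found. By Theorem 5.5,
it satisfies the hypothesis of Lemma 6.2. So $\Delta_j=i(c_j)$ is an integer, which contradicts $0<\Delta_j<1$.

{\bf Step 2.} {\it At least two of the $c_j$ are positive.}

By Proposition 6.1 we have $\sigma_+>1/2$. So there is a positive $c_j$. Suppose that it is the only one. By Theorem 5.5 and
Lemma 6.2, $\Delta_j=i(c_j)$ is a positive integer. If $c_j$ is not alternating, then $\Delta_j=i(c_j^2)-i(c_j)$ is even.
In both cases $\sigma_+=w_j/\Delta_j\le1/2$, a contradiction.

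Steps 1 and 2 prove Theorem 1.3. So either $r\ge\kappa\ge4$ or $r\ge2+2$, which is Theorem 1.2. \hfill\hb

{\bf Proof of Theorem 1.4.} We may assume that there are finitely many prime closed geodesics, so that (F) holds. Call $c_j$
{\it resonant} if $\rho_j=\rho$. For such a geodesic, the hypothesis gives $L_j=\Delta_j/\rho>\alpha$.

{\bf Step 1.} {\it The choice of an interval.}

Choose $\eta>0$ such that
$$ 6(n+2)\eta\le\ep_0,\qquad(6n+13)\eta<\min(\alpha,L_1,\dots,L_r),\qquad L_j>\alpha+3\eta\ \mbox{ for resonant }c_j. $$
Choose $s_0>2\alpha$ at distance less than $\eta/2$ from each of $2\alpha\Z,L_1\Z,\dots,L_r\Z$. Apply Lemma 5.4 with
$X=s_0+2\alpha$ and $\eta/2$. Add $s_0$ to the number it provides, and call the result $s$. Then
$$ |s-k\alpha|<\eta,\qquad|s-m_jL_j|<\eta\quad(1\le j\le r) $$
for some $k\in2\N$ and $m_j\in\N$. On $I=[s-\alpha-2\eta,s+\alpha+2\eta]$ the function $T$ is equal to its maximum, and
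(\ref{jump}) holds at every point of $I\cap\Sigma$.

Put $d=d_k$. For a resonant $c_j$, the only iterate with length in $I$ is $c_j^{m_j}$. We take $s$ so large that, for
non-resonant $c_j$ and $mL_j\in I$, all exponents of $K(c_j^m)$ are farther than $3n$ from $d$. Then for $|i-d|\le2n$, the
group $H_i(\Lm^t)$ does not change while $t$ moves in a component of $I\setminus(s-\eta,s+\eta)$.

{\bf Step 2.} {\it The maximum of $T$ is $1$.}

Let $l=k\pm1$, so that $l\in\K$, and let $a=l\alpha$. By (\ref{jump}), as $t$ passes $a$, the dimension of $H_{d_l+1}(Y^t)$
drops by one and that of $H_{d_l-1}(Y^t)$ rises by one. By Step 1, these changes come only from replacing $Q_{l-1}$ by $Q_l$ in
(\ref{Y}). The first change means that $B_l$ comes from $H_*(\Lm^t)$, for $t$ near $a$. The second means that $A_l$ does not.

Using Step 1 again, we see that $B_{k+1}$ comes from $H_*(\Lm^{s+\eta})$, and that $A_{k-1}$ does not come from
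$H_*(\Lm^{s-\eta})$. By the choice of $\eta$, the interval $[s+\eta,s+6(n+2)\eta]$ contains no critical value and lies in
$(k\alpha,(k+1)\alpha)$. By Theorem 4.2, $T=1$ on it. As it lies in $I$, we get $\max T=1$.

{\bf Step 3.} {\it Counting critical values.}

Now $P_t$ is a monomial for $t\in I\setminus\Sigma$. By the changes of dimension found in Step 2, $P_t=z^{d-n}$ just above
$(k-1)\alpha$, and $P_t=z^{d+n}$ just below $(k+1)\alpha$. Summing (\ref{jump}) over the points of $\Sigma$ strictly between
these two values gives
$$ \sum_aK_a=S_{k\alpha}+z^{d-n+1}+z^{d-n+3}+\dots+z^{d+n-1}. $$
Only the iterates $c_j^{m_j}$ of resonant geodesics can contribute to these exponents. The inequality in (\ref{jump}) gives
$K_a(1)\le1+S_a(1)$. Hence $K_a\ne0$ for at least $n$ different values of $a$. Each of them has the form $m_jL_j$, so
$r\ge n$. \hfill\hb

{\bf Proof of Corollary 1.5.} Let $\delta_0>(\lambda/(1+\lambda))^2$ be the minimum of the flag curvature. By \cite{Rad3},
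under (\ref{pinch}) every closed geodesic $c$ on $S^n$ has length $L\ge\pi(1+1/\lambda)$. Comparison of the index form with that
of constant curvature $\delta_0$ gives $\hat i(c)\ge(n-1)\sqrt{\delta_0}\,L/\pi>n-1$. So Theorem 1.4 applies. \hfill\hb

\begin{thebibliography}{99}

\bibitem{AbM} M. Abreu and L. Macarini, Multiplicity of closed Reeb orbits on contact manifolds with periodic
equivariant symplectic homology. arXiv:2607.01219.

\bibitem{Ano} D. V. Anosov, Geodesics in Finsler geometry. {\it Proc. I.C.M. (Vancouver, 1974)}, Vol. 2, 293--297.

\bibitem{BaL} V. Bangert and Y. Long, The existence of two closed geodesics on every Finsler 2-sphere.
{\it Math. Ann.} 346 (2010) 335--366.

\bibitem{BCS} D. Bao, S. S. Chern and Z. Shen, {\it An Introduction to Riemann--Finsler Geometry.} Springer, 2000.

\bibitem{Bre} G. Bredon, {\it Introduction to Compact Transformation Groups.} Academic Press, 1972.

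\bibitem{CaC} G. Carlsson and R. Cohen, The cyclic groups and the free loop space.
{\it Comment. Math. Helv.} 62 (1987) 423--449.

\bibitem{CDZ} Z. Chen, S. Deng and H. Zhang, Infinitely many closed geodesic images on simply connected compact
rank-one symmetric spaces. arXiv:2610.21054.

\bibitem{CGG} E. \c Cineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows:
towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

\bibitem{DoD} G. Dong and H. Duan, Multiplicity and non-hyperbolicity of closed geodesics on pinched Finsler
spheres. arXiv:2611.39404.

\bibitem{DuL} H. Duan and Y. Long, Multiple closed geodesics on bumpy Finsler $n$-spheres.
{\it J. Diff. Equa.} 233 (2007) 221--240. arXiv:0705.4327.

\bibitem{DLW} H. Duan, Y. Long and W. Wang, The enhanced common index jump theorem for symplectic paths and
non-hyperbolic closed geodesics on Finsler manifolds. {\it Calc. Var. PDE} 55 (2016), Art. 145.

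\bibitem{FaZ} Z. Fan and Z. Zhao, A mean index criterion for multiple closed characteristics. arXiv:2611.30783.

\bibitem{GGM} V. L. Ginzburg, B. Z. G\"urel and L. Macarini, Multiplicity of closed Reeb orbits on prequantization
bundles. {\it Israel J. Math.} 228 (2018) 407--453.

\bibitem{GrM} D. Gromoll and W. Meyer, Periodic geodesics on compact Riemannian manifolds.
{\it J. Diff. Geom.} 3 (1969) 493--510.

\bibitem{GKS} S. Guillermou, M. Kashiwara and P. Schapira, Sheaf quantization of Hamiltonian isotopies and
applications to nondisplaceability problems. {\it Duke Math. J.} 161 (2012) 201--245.

\bibitem{HiR} N. Hingston and H.-B. Rademacher, Resonance for loop homology of spheres.
{\it J. Diff. Geom.} 93 (2013) 133--174.

\bibitem{Joh} P. T. Johnstone, {\it Sketches of an Elephant}, Vol. 1. Oxford Univ. Press, 2002.

\bibitem{KaS} M. Kashiwara and P. Schapira, {\it Sheaves on Manifolds.} Springer, 1990.

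\bibitem{Kat} A. B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems.
{\it Math. USSR-Izv.} 7 (1973) 535--571.

\bibitem{LLo} C. Liu and Y. Long, Iterated index formulae for closed geodesics with applications.
{\it Science in China} 45 (2002) 9--28.

\bibitem{Liu} P. Liu, Multiplicity bounds for contractible closed Reeb orbits on prequantization bundles.
arXiv:2610.24557.

\bibitem{Lon} Y. Long, {\it Index Theory for Symplectic Paths with Applications.} Birkh\"auser, 2002.

\bibitem{OAI} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere. Preprint, September 2026,
github.com/openai/math.

\bibitem{Rad1} H.-B. Rademacher, On the average indices of closed geodesics. {\it J. Diff. Geom.} 29 (1989) 65--83.

\bibitem{Rad2} H.-B. Rademacher, {\it Morse-Theorie und geschlossene Geod\"atische.} Bonner Math. Schriften 229, 1992.

\bibitem{Rad3} H.-B. Rademacher, A sphere theorem for non-reversible Finsler metrics.
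{\it Math. Ann.} 328 (2004) 373--387.

\bibitem{Rad4} H.-B. Rademacher, The second closed geodesic on Finsler spheres of dimension $n>2$.
{\it Trans. Amer. Math. Soc.} 362 (2010) 1413--1421.

\bibitem{SeT} P. Seidel and R. Thomas, Braid group actions on derived categories of coherent sheaves.
{\it Duke Math. J.} 108 (2001) 37--108.

\bibitem{She} E. Shelukhin, On the Hofer--Zehnder conjecture. {\it Ann. of Math.} 195 (2022) 775--839.

\bibitem{Wan} W. Wang, On a conjecture of Anosov. {\it Adv. Math.} 230 (2012) 1597--1617.

\bibitem{Whi} J. H. C. Whitehead, Convex regions in the geometry of paths. {\it Quart. J. Math.} 3 (1932) 33--42.

\bibitem{Zil} W. Ziller, Geometry of the Katok examples. {\it Ergod. Th. Dynam. Sys.} 3 (1983) 135--157.

\end{thebibliography}

\end{document}
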